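\documentclass{llncs}
\usepackage{amsmath,amssymb}
\def\E{\mathcal{E}}
\def\conf{\mathrel{\#}}

\title{Assouad--Nagata dimension of cube complexes using cut-off events}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We consider the following {\em covering problem}: given a CAT(0) cube complex of
dimension $D$ and a scale $s$, cover the complex by a number of $s$-separated
families of sets of diameter $O(s)$, where this number does not depend on $s$.
By a theorem of Wright, $D+1$ families suffice if the diameters are only required
to be bounded. We prove that $D+1$ families also suffice for linear diameters.
So the Assouad--Nagata dimension of a finite-dimensional CAT(0) cube complex equals
its dimension, with no assumption of local finiteness. The proof views the complex
as an event structure, and summarizes it at scale $s$ by a cut-off rule resembling
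one for net unfoldings. We also show that {\em median metric spaces} of rank $D$ have
Assouad--Nagata dimension at most $D$, and that the geodesic ones are
quasi-isometric to CAT(0) cube complexes.
\end{abstract}

\section{Introduction}

We deal with a basic question about the geometry of CAT(0) cube complexes or,
equivalently, of the state spaces of event structures. A metric space has
{\em asymptotic dimension} at most $D$ if, for every $s>0$, its points can be coloured
with $D+1$ colours so that a walk which keeps its colour and makes jumps of length at
most $s$ stays within some distance $f(s)$ of its origin. It has
{\em Assouad--Nagata dimension} at most $D$ if one can take $f(s)=Cs$.
The linear bound is what one needs for extending Lipschitz maps \cite{LS05}, and it is
a much stronger requirement: there are groups of finite asymptotic dimension and
infinite Assouad--Nagata dimension \cite{Now07}. Wright proved that a CAT(0) cube
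complex of dimension $D$ has asymptotic dimension at most $D$ \cite{Wri12}.
To our knowledge it has remained open whether its Assouad--Nagata dimension must be
finite, even when a group acts on it properly and cocompactly.

The answer is easy for a finite product of trees, since each tree can be cut
at regularly spaced depths. One could therefore hope to embed every complex
isometrically into such a product. This is impossible, already for complexes of
bounded degree \cite{Che12,CH13}.

We follow a different route, which has a parallel in the work of Esparza, Jezequel, and Schwoon on
net unfoldings \cite{EJS13}. They {\em summarize} a concurrent system by hiding the
events outside an interface, and they control the hidden behaviour by declaring an
event a {\em cut-off} when its past contains a suitable {\em companion}. They observe
that concurrency makes it unsound to accept arbitrary causes as companions.
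Their rule accepts only {\em strong} causes, which are rare enough to prevent
interference by concurrent events, yet occur in every infinite run.
Our rule has a similar form in a metric setting, where a companion has to be close
instead of reaching the same state. The events that are not cut off form an interface,
and the resulting summary is a copy of the complex shrunk by any prescribed factor, with
a distortion that does not depend on the factor. From this we derive the optimal
bound $D$ for the Assouad--Nagata dimension (Theorem~\ref{thm:main}). We then add
weights to the events and extend the results to median metric spaces
(Theorems~\ref{thm:median} and~\ref{thm:qi}).

{\bf Related work.} The closest result is Wright's theorem. Its proof iterates a step
that two-colours the hyperplanes and contracts the complex. Each round may lose a
constant factor, and so the bound obtained is not linear. We do not use the theorem, but
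we borrow one of its main tools: our ranks are a version of Wright's {\em rank vectors},
and the preference for predecessors of maximal rank is also his. The coordinates in the
proof of Theorem~\ref{thm:reduction} play the role of his projection onto a cube complex.
What we add is a bound valid at all scales (Lemma~\ref{lem:entries}) and a cut-off
rule that reaches any scale in a single round. The strong causality of \cite{EJS13}
refers to the components of a parallel composition, which a cube complex does not
have. Ours plays a similar role, but is defined by means of ranks.

Before Wright's theorem, finite-dimensional CAT(0) cube complexes were known to have
Property~A \cite{BCGNW09}, and this was later extended to coarse median spaces under
additional geometric hypotheses \cite{SW17}. Embeddings into finite products of trees
give finite Assouad--Nagata dimension for particular classes, such as the universal
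covers of compact special complexes \cite{HW08} and the hyperbolic complexes of bounded
degree \cite{Hag08}. The correspondence between cube complexes and event structures has
been used in the opposite direction, to refute conjectures in concurrency theory
\cite{Che12,CC20}.

\section{Preliminaries}

\subsection{Event structures}

An {\em event structure} $\E=(E,\le,\conf)$ consists of a partially ordered set of
{\em events} and an irreflexive, symmetric {\em conflict} relation. The {\em past}
$[e]=\{g \mid g\le e\}$ of every event is finite, and $e\conf f\le f'$ implies
$e\conf f'$. We write $[e)=[e]\setminus\{e\}$. Two events are {\em concurrent} if they are
incomparable and not in conflict. The {\em dimension} of $\E$ is the supremum of the sizes
of its sets of pairwise concurrent events. For $g\le e$, we let $\ell(g,e)$ be the
largest $n$ such that there is a chain $g=h_0<h_1<\dots<h_n=e$.

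A {\em configuration} is a finite, downward closed, conflict-free set of events.
The {\em domain} of $\E$ is the set of configurations with the distance
$d(c,c')=|c\setminus c'|+|c'\setminus c|$. One can go from $c$ to $c'$, through
$c\cap c'$, by removing or adding $d(c,c')$ events one at a time.

A {\em step} is a set $x=c'\setminus c$, where $c\subseteq c'$ are configurations.
Equivalently, it is an upward closed subset of a configuration. Steps are {\em convex}:
if $g\le h\le e$ and $g,e\in x$, then $h\in x$.

Throughout the paper $\E$ has dimension at most $D\ge1$. An antichain contained in a
configuration then has at most $D$ events, and Dilworth's theorem gives:
\begin{equation}\label{eq:dil}
\text{every subset of a configuration is a union of at most $D$ chains.}
\end{equation}

\subsection{Cube complexes}

We use CAT(0) cube complexes only through the following fact
\cite{BC93,Che00,Rol98} (see also \cite[Section~3]{CC20}).
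{\em The vertex set of a CAT(0) cube complex of dimension $D$, with the distance of the
1-skeleton, is isometric to the domain of an event structure of dimension $D$.}
To obtain it, fix a base vertex and take as events the halfspaces that do not contain
it. Put $e\le f$ if $f\subseteq e$, and $e\conf f$ if $e\cap f=\emptyset$. A vertex
corresponds to the set of events containing it.

\subsection{Assouad--Nagata dimension}

An {\em $s$-path} in a metric space is a finite sequence of points in which consecutive
points are at distance at most $s$. A colouring of the points is {\em $(s,R)$-bounded} if
the endpoints of every monochromatic $s$-path are at distance at most $R$. The space has
{\em Assouad--Nagata dimension at most $D$, with constant $C$}, if for every $s>0$ it has
an $(s,Cs)$-bounded colouring with $D+1$ colours. This is one of the standard equivalent
definitions \cite{LS05}.

\section{The Interface Problem}

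An {\em interface} is a set $W\subseteq E$, whose elements are called {\em visible}.
A step is {\em silent} if it contains no visible event. Given an integer $r\ge1$, a step
is {\em shallow} if each of its chains has at most $r$ events. By convexity, any two events
$g\le e$ of a shallow step satisfy $\ell(g,e)<r$. We look for an interface that sees
about one event out of $r$ in every step.

\begin{definition}[Interface problem]
An interface is {\em $(K,L)$-balanced at scale $r$} if every shallow step has at most $K$
visible events, and every silent step has at most $Lr$ events. The problem is to find
$K,L\ge1$, depending only on $D$, such that $\E$ has a $(K,L)$-balanced interface at
every scale.
\end{definition}

The {\em summary} $\E|_W$ is the restriction of $\le$ and $\conf$ to $W$. It is an event
structure of dimension at most $D$, and $c\cap W$ is one of its configurations whenever
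$c$ is a configuration of $\E$. For a balanced interface, summarizing amounts to
dividing distances by $r$.

\begin{lemma}\label{lem:summary}
Let $W$ be $(K,L)$-balanced at scale $r$. Let $c,c'$ be configurations, and let
$\delta=d(c\cap W,c'\cap W)$. Then
$$\delta\le K\,(d(c,c')/r+2)\qquad\text{and}\qquad d(c,c')\le (L+1)\,r\,(\delta+2).$$
\end{lemma}

\begin{proof}
Take a step with $m$ events, $n$ of them visible, and list it in an order compatible with
$\le$. Every segment of the list is a step. Cutting the list into segments of at most $r$
events gives $n\le K(m/r+1)$. Cutting it at the visible events gives
$m\le n+(n+1)Lr\le(L+1)r(n+1)$. Now add up these inequalities for the steps
$c\setminus c'$ and $c'\setminus c$. \qed
\end{proof}

The next theorem reduces the covering problem to the interface problem.

\begin{theorem}\label{thm:reduction}
If $\E$ has a $(K,L)$-balanced interface at every scale, then its domain has
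Assouad--Nagata dimension at most $D$, with constant $4K(D+1)(D+L)$.
\end{theorem}

\begin{proof}
For $s<1$ all $s$-paths are constant, so let $s\ge1$. Choose an integer $r$ with
$K(D+1)s<r\le 2K(D+1)s$, and let $W$ be balanced at scale $r$.
For an event $g$ and a configuration $c$, define
$$n_g(c)=|\{h\in c\mid g\le h\}|,\qquad \psi_g(c)=\min(1,\,n_g(c)/r).$$
For $w\in W$, define
$$t_w(c)=\sum_{v\in W,\ v\ge w}\psi_v(c)\;-\sum_{v\in W,\ v<w}\bigl(1-\psi_v(c)\bigr).$$
In both sums the terms are nonnegative, and only finitely many are nonzero.
These coordinates have three properties.

\begin{itemize}
\item[(a)] If $t_w(c)>0$, then $w\in c$. If $n_w(c)\ge r$, then $t_w(c)\ge1$.\\
In the first case some $v\ge w$ has $\psi_v(c)>0$, and so $v$ and $w$ belong to $c$.
In the second case $\psi_v(c)=1$ for all $v\le w$.

\item[(b)] If $w<w'$, then $t_w(c)\ge t_{w'}(c)+1$.\\
The first sum for $w$ exceeds the first sum for $w'$ by at least $\psi_w(c)$.
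The second sum for $w'$ exceeds the second sum for $w$ by at least $1-\psi_w(c)$.

\item[(c)] $|t_w(c)-t_w(c')|\le K\,d(c,c')/r$.\\
It suffices to consider $c'=c\cup\{e\}$. Each $\psi_v$ changes by at most $1/r$, and it
changes only if $v$ belongs to $x=\{h\in c'\mid n_h(c')\le r\}$. The set $x$ is upward
closed in $c'$ and has no chain of $r+1$ events. So it is a shallow step, and contains at
most $K$ visible events.
\end{itemize}

By (a) and (b), the events $w\in W$ with $0<t_w(c)<1$ form an antichain contained in $c$.
There are at most $D$ of them, and so one of the $D+1$ open intervals
$J_k=\bigl(\frac{k}{D+1},\frac{k+1}{D+1}\bigr)$, $0\le k\le D$, contains none of the
numbers $t_w(c)$. We colour $c$ with the least such $k$, and put
$$S(c)=\Bigl\{w\in W \Bigm| t_w(c)\ge\tfrac{k+1}{D+1}\Bigr\}.$$
If $c$ and $c'$ both have colour $k$ and $d(c,c')\le s$, then by (c) every coordinate
changes by less than $1/(D+1)$. No coordinate can jump over $J_k$, and so $S(c)=S(c')$.
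Hence $S$ is constant along monochromatic $s$-paths.

It remains to bound $d(c,c')$ when $S(c)=S(c')$. Consider the configuration
$c^-=\{h\in c\mid n_h(c)\ge r\}$. The chains of $c\setminus c^-$ have fewer than $r$
events, and so $|c\setminus c^-|\le Dr$ by (\ref{eq:dil}). By (a) we have
$c^-\cap W\subseteq S(c)=S(c')\subseteq c'$. Therefore the step $c^-\setminus c'$ is
silent, and has at most $Lr$ events. We get $|c\setminus c'|\le(D+L)r$ and, by symmetry,
$$d(c,c')\le2(D+L)r\le4K(D+1)(D+L)s.$$ \qed
\end{proof}

We construct $W$ by examining the events in order of increasing size of their pasts.
An event satisfying a certain criterion is declared a {\em cut-off} and is hidden.
All other events are visible. Unlike in an unfolding algorithm, the successors of a
cut-off are still examined. Our criteria depend only on decisions taken in $[e)$,
and so they define $W$ by induction, also when $\E$ is infinite.

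\section{Two Attempts}

Two natural criteria fail, and the way they fail points to the right one. For $r\ge2$,
the {\em staircase} is the conflict-free event structure whose order is generated by
$$a_0<a_1<a_2<\cdots,\qquad b_0<b_1<b_2<\cdots,\qquad a_{ri}<b_i\quad(i\ge0).$$
It has dimension two. For every $n$ the set $\{b_0,\dots,b_n\}$ is a step, because it can
be added to the configuration $\{a_0,\dots,a_{rn}\}$.

\subsection{First attempt}

The {\em depth} of $e$ is the maximum of $\ell(g,e)$ over all $g\le e$.

\begin{quote}
{\bf Cut-off definition 1.} An event is a cut-off if its depth is not a multiple of $r$.
\end{quote}

In a product of $D$ trees, a step consists of at most $D$ chains with consecutive depths,
and we obtain a $(D,D)$-balanced interface. In general, however, the depth can jump.
In the staircase $b_i$ has depth $ri+1$, and so all the steps $\{b_0,\dots,b_n\}$ are silent.
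Choosing another residue does not help: either none of the $b_i$ is visible, or all of
them are.

\subsection{Second attempt}

To be insensitive to such jumps, we can hide an event only when some visible event, its
{\em companion}, occurred shortly before.

\begin{quote}
{\bf Cut-off definition 2.} An event $e$ is a cut-off if some visible event $g<e$
satisfies $\ell(g,e)<r$.
\end{quote}

The visible events of a shallow step now form an antichain, and so the first half of the
problem is solved with $K=D$. The second half is not. In the staircase all the events
$a_{ri}$ are visible, and $\ell(a_{ri},b_i)=1$. So every $b_i$ is a cut-off with
companion $a_{ri}$, and again there are silent steps of any size.

\section{The Solution}

In the last example the step $\{b_0,\dots,b_n\}$ draws a fresh companion from outside for
each of its events. All these companions but the first are concurrent with $b_0$.
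As in \cite{EJS13}, the remedy is to accept only some causes as companions. We give
every non-minimal event a single {\em parent}, chosen so that only boundedly many parent
links lead into any step. The choice is guided by ranks, following \cite{Wri12}.

\begin{definition}[Rank]
We define functions $\rho_D,\rho_{D-1},\dots,\rho_2\colon E\to\mathbb N$, in this order.
For $1\le j\le D$, write $g\sim_j e$ if $\rho_i(g)=\rho_i(e)$ for all $i$ with $j<i\le D$.
A {\em $j$-base} of $e$ is an antichain $A\subseteq[e)$ of size $j$ such that $a\sim_j e$ for
all $a\in A$. By induction on $|[e]|$, let
$$\rho_j(e)=\max\Bigl\{\,1+\min_{a\in A}\rho_j(a)\Bigm| A\text{ is a $j$-base of }e\Bigr\},$$
where $\max\emptyset=0$. The {\em rank} of $e$ is $\rho(e)=(\rho_D(e),\dots,\rho_2(e))$.
Ranks are compared lexicographically.
\end{definition}

Notice that $\sim_D$ relates all events, and that $\sim_1$ is equality of ranks.

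\begin{lemma}\label{lem:rank}
\begin{itemize}
\item[(1)] If $g\le e$, then $\rho(g)\le\rho(e)$.
\item[(2)] For $1\le j\le D$, there is no antichain $B\subseteq[e)$ of size $j+1$ such that
$b\sim_j e$ for all $b\in B$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If the ranks differ, let $j$ be the largest index with $\rho_j(g)\ne\rho_j(e)$.
Then $g\sim_j e$, and so every $j$-base of $g$ is a $j$-base of $e$. Hence
$\rho_j(g)\le\rho_j(e)$.

(2) For $j=D$ this holds because $[e)$ is a configuration. For $j<D$, such a set $B$ would
be a $(j+1)$-base of $e$ with $\rho_{j+1}(b)=\rho_{j+1}(e)$ for all $b\in B$. This would give
$\rho_{j+1}(e)\ge1+\rho_{j+1}(e)$. \qed
\end{proof}

By Lemma~\ref{lem:rank}(1), if $[e)$ is nonempty then its largest rank is attained at one
of its maximal events.

\begin{definition}[Strong cause]
For every non-minimal event $e$, fix a maximal event $p(e)$ of $[e)$ whose rank is the
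largest in $[e)$, and call it the {\em parent} of $e$. An event $g$ is a
{\em strong cause} of $e$, written $g\ll e$, if $g=p^n(e)$ for some $n\ge1$.
\end{definition}

In the staircase, $\rho_2(b_i)=1$ for $i\ge1$, and all other events have $\rho_2=0$.
So $p(b_i)=b_{i-1}$ for all $i\ge2$, as we wished. The next two lemmas show that parents are
well chosen in every event structure. A {\em ladder} over a configuration $c$ is a
chain $f_1<\dots<f_m$ of events outside $c$ such that $p(f_i)\in c$ for all $i\ge2$.

\begin{lemma}\label{lem:ladder}
A ladder has at most $2^D-1$ events.
\end{lemma}

\begin{proof}
Call a ladder {\em $j$-flat} if all its events are related by $\sim_j$. Every ladder is
$D$-flat. We prove by induction on $j$ that a $j$-flat ladder $f_1<\dots<f_m$ over $c$
satisfies $m\le2^j-1$.

We can assume $m\ge2$. Let $g=p(f_m)$. The choice of parents and
Lemma~\ref{lem:rank}(1) give
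\begin{equation}\label{eq:mono}
\rho(f_1)\le\dots\le\rho(f_{m-1})\le\rho(g)\le\rho(f_m).
\end{equation}
Since $f_1\sim_j f_m$, it follows that $g\sim_j f_m$. Moreover, since $g\in c$ and
$f_1\notin c$,
\begin{equation}\label{eq:notabove}
\text{no event $a\le g$ satisfies $f_1\le a$.}
\end{equation}

\noindent{\bf Base case.} Let $j=1$. The events $f_1$ and $g$ belong to $[f_m)$. We have
$f_1\not\le g$ by (\ref{eq:notabove}), and $g\not<f_1$ because $g$ is maximal in $[f_m)$.
So $\{f_1,g\}$ is an antichain contradicting Lemma~\ref{lem:rank}(2). Hence $m\ge2$ is
impossible.

\smallskip
\noindent{\bf Inductive step.} Let $j\ge2$. We claim that $\rho_j(g)\le\rho_j(f_1)+1$.
Otherwise $g$ has a $j$-base $A$ such that $\rho_j(a)>\rho_j(f_1)$ for all $a\in A$.
Each $a\in A$ also satisfies $a\sim_j g\sim_j f_1$, and so $\rho(a)>\rho(f_1)$.
Thus $a\not\le f_1$ by Lemma~\ref{lem:rank}(1), while $f_1\not\le a$ by
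(\ref{eq:notabove}). So $A\cup\{f_1\}$ is an antichain of size $j+1$ in $[f_m)$, whose
events are all related to $f_m$ by $\sim_j$. This contradicts Lemma~\ref{lem:rank}(2) and
proves the claim.

By the claim and (\ref{eq:mono}), the sequence $\rho_j(f_1),\dots,\rho_j(f_{m-1})$ is
nondecreasing and takes at most two values. So $f_1<\dots<f_{m-1}$ splits into at most
two $(j-1)$-flat ladders over $c$, and $m\le2(2^{j-1}-1)+1=2^j-1$. \qed
\end{proof}

From now on let $M=D(2^D-1)$. An {\em entry} of a step $x$ is an event of $x$ that has no
parent in $x$. If we start at $e\in x$ and follow parents as long as they belong to $x$, we
stop at an entry $z$, called {\em the entry of $e$}. Then $z=e$ or $z\ll e$, and every strong
cause of $e$ outside $x$ is a strong cause of $z$.

\begin{lemma}\label{lem:entries}
Every step has at most $M$ entries.
\end{lemma}

\begin{proof}
Let $x=c'\setminus c$ with $c\subseteq c'$, and let $f_1<\dots<f_m$ be entries of $x$.
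For $i\ge2$ the event $f_i$ has a parent, which belongs to $c'\setminus x=c$. So every chain
of entries is a ladder over $c$. Apply Lemma~\ref{lem:ladder} and (\ref{eq:dil}). \qed
\end{proof}

Neither the relation $\ll$ nor the bound $M$ depends on $r$. The scale appears only in the
final criterion.

\begin{definition}[Cut-off]\label{def:cutoff}
An event $e$ is a cut-off if some visible event $g\ll e$, called a {\em companion} of $e$,
satisfies $\ell(g,e)<r$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\E$ have dimension at most $D$. For every $r\ge1$, the interface given by
Definition~\ref{def:cutoff} is $(M^2,DM)$-balanced at scale $r$. Consequently the domain
of $\E$, and so the vertex set of any CAT(0) cube complex of dimension at most $D$, has
Assouad--Nagata dimension at most $D$, with constant
$$C_D=4D(D+1)M^2(M+1).$$
\end{theorem}

\begin{proof}
The second statement follows from the first and Theorem~\ref{thm:reduction}. We prove the
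two conditions of balance separately.

\smallskip
\noindent{\bf Silent steps.} Suppose that a silent step $x$ has more than $DMr$ events.
By Lemma~\ref{lem:entries}, more than $Dr$ of them have the same entry $z$. By
(\ref{eq:dil}), these contain a chain of $r+1$ events, whose last event $e$ satisfies
$\ell(z,e)\ge r$. Since $x$ is silent, $e$ has a companion $g$, and $g\notin x$. So
$g\ll z$, and $\ell(g,e)\ge\ell(z,e)\ge r$. This contradicts the definition of a companion.

\smallskip
\noindent{\bf Shallow steps.} Let $x=c'\setminus c$ be shallow, with $c\subseteq c'$. Since
$\ell(g,e)<r$ for all $g\le e$ in $x$, we have:
\begin{equation}\label{eq:novis}
\text{a visible event of $x$ has no visible strong cause in $x$.}
\end{equation}
Let $e_1<\dots<e_m$ be visible events of $x$ with the same entry $z$. We claim that
$e_1\not\le p(e_i)$ for every $i\ge2$.

Suppose that $e_1\le h$, where $h=p(e_i)$. Then $h\in x$ by convexity, and by
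(\ref{eq:novis}) applied to $e_i$ the event $h$ is a cut-off. Let $g$ be a companion of $h$.
It is visible and $g\ll h\ll e_i$, and so $g\notin x$, again by (\ref{eq:novis}). Therefore
$g\ll z$, and since $z$ is also the entry of $e_1$ we get $g\ll e_1$. Finally,
$g\le e_1\le h$ implies $\ell(g,e_1)\le\ell(g,h)<r$. So $g$ is a companion of the visible
event $e_1$, a contradiction.

By the claim, $e_1<\dots<e_m$ is a ladder over the configuration
$\{f\in c'\mid e_1\not\le f\}$, and so $m\le2^D-1$. By (\ref{eq:dil}), at most $M$ visible
events of $x$ have entry $z$. As there are at most $M$ entries, $x$ has at most $M^2$ visible
events. \qed
\end{proof}

The bound $D$ is attained by the grid $\mathbb Z^D$. The theorem also applies to
groups. If a finitely generated group embeds quasi-isometrically into a CAT(0) cube complex
of dimension $D$, then pulling back the colourings shows that its word metric has
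Assouad--Nagata dimension at most $D$. This covers every group acting properly and
cocompactly on such a complex.

\section{Extensions: Weights and Median Spaces}

Since our constants depend only on $D$, the results survive when events are subdivided.
We use this to treat events of arbitrary lengths, and then continuous spaces.

\subsection{Weights}

Let $\E$ be finite, and give each event a weight $\omega(e)>0$. The {\em weighted distance}
$d_\omega(c,c')$ is the total weight of the symmetric difference of $c$ and $c'$.

\begin{lemma}\label{lem:weights}
Let $0<\varepsilon\le\omega(e)$ for all $e$. There is an event structure $\hat\E$ of dimension
at most $D$ and a map $c\mapsto\hat c$ between the domains of $\E$ and $\hat\E$ such that
$$d_\omega(c,c')\le\varepsilon\,d(\hat c,\hat c')\le2\,d_\omega(c,c').$$
\end{lemma}

\begin{proof}
Replace each event $e$ by a chain of $\lceil\omega(e)/\varepsilon\rceil$ copies. Copies of
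distinct events inherit the order and conflict of their originals. Pairwise concurrent
copies come from distinct, pairwise concurrent events, and so the dimension is unchanged.
Let $\hat c$ consist of all copies of the events of $c$. The inequalities follow from
$\omega(e)\le\varepsilon\lceil\omega(e)/\varepsilon\rceil\le2\omega(e)$. \qed
\end{proof}

\subsection{Median spaces}

In a metric space $(X,d)$, the {\em interval} $I(x,y)$ is the set of points $z$ such that
$d(x,z)+d(z,y)=d(x,y)$. The space is {\em median} if $I(x,y)\cap I(y,z)\cap I(z,x)$ always
consists of a single point $\mu(x,y,z)$. Then $(X,\mu)$ is a {\em median algebra}, and
$I(x,y)=\{z\mid\mu(x,y,z)=z\}$. The {\em rank} of a median algebra, not to be confused
with the rank of an event, is the supremum of the $n$ such that $\{0,1\}^n$ is a subalgebra.
In a domain, the median of three configurations is the set of events that belong to at
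least two of them. We need the following standard facts \cite{Rol98,Bow13,Bow16}.

\begin{itemize}
\item[(F1)] Every finite subset of a median algebra is contained in a finite subalgebra.
Passing to a subalgebra or a quotient does not increase the rank.
\item[(F2)] The intervals of a median algebra are distributive lattices. If they are all
finite, the algebra is the vertex set of a CAT(0) cube complex whose dimension is the rank.
\item[(F3)] A finite median space of rank at most $D$ is isometric to the domain of a finite
event structure of dimension at most $D$, with a weighted distance.
\end{itemize}

\begin{theorem}\label{thm:median}
Every median metric space $X$ of rank at most $D$ has Assouad--Nagata dimension at most
$D$, with constant $2C_D$.
\end{theorem}

\begin{proof}
Fix $s>0$, and let $F$ be a finite subalgebra. Represent $F$ by (F3), apply
Lemma~\ref{lem:weights}, and colour the domain of $\hat\E$ by Theorem~\ref{thm:main} at
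scale $2s/\varepsilon$. An $s$-path of $F$ is mapped to a $(2s/\varepsilon)$-path, and so the
induced colouring of $F$ is $(s,2C_Ds)$-bounded.

Thus the colourings of $X$ whose restriction to $F$ is $(s,2C_Ds)$-bounded form a nonempty
closed subset of the compact space $\{0,\dots,D\}^X$. By (F1) these subsets have the finite
intersection property. A colouring that belongs to all of them is $(s,2C_Ds)$-bounded,
because every $s$-path lies in some $F$. \qed
\end{proof}

A whole CAT(0) cube complex of dimension $D$, with its piecewise $\ell^1$ metric, is a median
space of rank $D$. This metric differs from the CAT(0) metric by a factor of at most
$\sqrt D$. Since the complex contains a $D$-cube, and the Assouad--Nagata dimension is at
least the topological dimension \cite{LS05}, we obtain:

\begin{corollary}
A CAT(0) cube complex of finite dimension $D$ has Assouad--Nagata dimension exactly $D$.
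\end{corollary}

Summaries also pass to the limit.

\begin{theorem}\label{thm:qi}
Every geodesic median metric space $X$ of rank at most $D$ has a median-preserving
quasi-isometry onto the vertex set of a CAT(0) cube complex of dimension at most $D$.
Its constants depend only on $D$.
\end{theorem}

\begin{proof}
Let $K=M^2$ and $L=DM$. For a finite subalgebra $F$, apply (F3) and
Lemma~\ref{lem:weights} with some $\varepsilon\le1$. Let $W$ be the interface of $\hat\E$
given by Theorem~\ref{thm:main} at scale $r=\lceil1/\varepsilon\rceil$, and put
$\delta_F(x,y)=d(\hat x\cap W,\hat y\cap W)$. This is an integer-valued pseudometric on $F$.
Since $1\le\varepsilon r\le2$, Lemma~\ref{lem:summary} shows that $\delta=\delta_F$ satisfies
(i) below. Since $x\mapsto\hat x\cap W$ preserves medians, it also satisfies (ii) and (iii).
\begin{itemize}
\item[(i)] $\delta(x,y)\le2K(d(x,y)+1)$ and $d(x,y)\le2(L+1)(\delta(x,y)+2)$.
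\item[(ii)] $\delta(\mu(x,y,z),\mu(x',y,z))\le\delta(x,x')$.
\item[(iii)] $\delta(x,y)=\delta(x,m)+\delta(m,y)$ for $m=\mu(x,y,z)$.
\end{itemize}
By (F1) there is an ultrafilter on the set of finite subalgebras that contains
$\{F\mid x\in F\}$ for every $x\in X$. By (i), for fixed $x,y$ the numbers $\delta_F(x,y)$
range over a finite set. Their limits along the ultrafilter define an integer-valued
pseudometric $\delta$ on $X$ satisfying (i)--(iii).

By (ii), identifying the points at $\delta$-distance zero yields a median algebra $Y$ and a
surjective homomorphism $\pi\colon X\to Y$. By (iii), the induced metric $\delta$ is additive
along the chains of every interval of $Y$. So these intervals are distributive lattices of
finite height, and hence finite. By (F1) and (F2), $Y$ is the vertex set of a CAT(0) cube
complex of dimension at most $D$. Additivity also shows that its graph distance satisfies
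$d_Y\le\delta$.

Conversely, suppose that $\pi(x)$ and $\pi(y)$ are adjacent. A geodesic from $x$ to $y$ lies
in $I(x,y)$, and so $\pi$ maps it onto $\{\pi(x),\pi(y)\}$. Two of its points at distance at
most $1$ have different images, and (i) gives $\delta(x,y)\le4K$. Hence
$d_Y\le\delta\le4K\,d_Y$ on $Y$, and by (i) the map $\pi$ is a quasi-isometry. \qed
\end{proof}

\section{Conclusions}

We have determined the Assouad--Nagata dimension of finite-dimensional CAT(0) cube
complexes, and bounded that of median spaces by their rank. The argument rests on one
relation of strong causality which serves at every scale. Restricting companions to strong
causes turns a greedy cut-off rule into a rescaling of the complex with uniform distortion.

Our constant $C_D$ is exponential in $D$, and we do not know whether a polynomial constant is
possible. The results do not give a quasi-isometric embedding into a finite product of
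trees. Nor do they cover coarse median spaces, where the error in approximating a
finite set by a cube complex may grow with the size of the set.

\begin{thebibliography}{99}

\bibitem{BC93} J.-P. Barth\'elemy and J. Constantin.
Median graphs, parallelism and posets. {\em Discrete Math.} 111, 1993.

\bibitem{Bow13} B. H. Bowditch.
Coarse median spaces and groups. {\em Pacific J. Math.} 261, 2013.

\bibitem{Bow16} B. H. Bowditch.
Some properties of median metric spaces. {\em Groups Geom. Dyn.} 10, 2016.

\bibitem{BCGNW09} J. Brodzki, S. J. Campbell, E. Guentner, G. A. Niblo, and N. J. Wright.
Property A and CAT(0) cube complexes. {\em J. Funct. Anal.} 256, 2009.

\bibitem{CC20} J. Chalopin and V. Chepoi.
A counterexample to Thiagarajan's conjecture on regular event structures.
{\em J. Comput. Syst. Sci.} 113, 2020. arXiv:1605.08288.

\bibitem{Che00} V. Chepoi.
Graphs of some CAT(0) complexes. {\em Adv. Appl. Math.} 24, 2000.

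\bibitem{Che12} V. Chepoi.
Nice labeling problem for event structures: a counterexample.
{\em SIAM J. Comput.} 41, 2012. arXiv:1107.1207.

\bibitem{CH13} V. Chepoi and M. F. Hagen.
On embeddings of CAT(0) cube complexes into products of trees via colouring hyperplanes.
{\em J. Combin. Theory Ser. B} 103, 2013.

\bibitem{EJS13} J. Esparza, L. Jezequel, and S. Schwoon.
Computation of summaries using net unfoldings. arXiv:1310.2143, 2013.

\bibitem{Hag08} F. Haglund.
{\em Aspects combinatoires de la th\'eorie g\'eom\'etrique des groupes}.
Habilitation thesis, Universit\'e Paris-Sud, 2008.

\bibitem{HW08} F. Haglund and D. T. Wise.
Special cube complexes. {\em Geom. Funct. Anal.} 17, 2008.

\bibitem{LS05} U. Lang and T. Schlichenmaier.
Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions.
{\em Int. Math. Res. Not.} 2005(58), 2005.

\bibitem{Now07} P. W. Nowak.
On exactness and isoperimetric profiles of discrete groups. {\em J. Funct. Anal.} 243, 2007.

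\bibitem{Rol98} M. Roller.
{\em Poc sets, median algebras and group actions}.
Habilitation thesis, Universit\"at Regensburg, 1998.

\bibitem{SW17} J. \v{S}pakula and N. Wright.
Coarse medians and Property A. {\em Algebr. Geom. Topol.} 17, 2017.

\bibitem{Wri12} N. Wright.
Finite asymptotic dimension for CAT(0) cube complexes. {\em Geom. Topol.} 16, 2012.

\end{thebibliography}

\end{document}
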